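# Spherical configurations occur at all large scales in sets of positive density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a set of $n$ points on a sphere. We prove that every measurable subset of $\mathbb R^n$ of positive upper Banach density contains a congruent copy of $\lambda X$ for all sufficiently large $\lambda$. This proves a conjecture of Lyall and Magyar. Together with Graham's counterexamples for non-spherical sets, it classifies the configurations for which Bourgain's simplex theorem holds in some dimension. Dimension $3$ suffices for cyclic quadrilaterals, and dimension $k+1$ for $k$-dimensional boxes.

## 1. Introduction

The upper Banach density of a measurable set $A\subset\mathbb R^d$ is
$$\lim_{R\to\infty}\ \sup_x\ R^{-d}\,|A\cap(x+[0,R]^d)|.$$
Say that a finite set $X$ *occurs at all large scales in* $\mathbb R^d$ if every $A\subset\mathbb R^d$ of positive upper Banach density contains a congruent copy of $\lambda X$ for every $\lambda\ge\lambda_0(A,X)$. Call $X$ *spherical* if it lies on a sphere, and write $\dim X$ for the dimension of its affine hull.

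### Previous results

- Two-point sets occur at all large scales in $\mathbb R^2$ (Furstenberg–Katznelson–Weiss [7], Falconer–Marstrand [5]).
- Nondegenerate $k$-dimensional simplices occur at all large scales in $\mathbb R^{k+1}$ (Bourgain [2]).
- A non-spherical set does not occur at all large scales in any dimension (Graham [8]). Every finite set does if arbitrarily small errors in the positions of its points are allowed (Ziegler [24]).
- A product of simplices of dimensions $k_1,\dots,k_r$ occurs at all large scales in dimension $\sum_j(k_j+1)$ (Lyall–Magyar [17]; see also Durcik–Kovač [4]). For a $k$-dimensional box this is dimension $2k$. Kovač [11] records that smaller dimensions were undecided, even for cubes.

To my knowledge, subsets of products of simplices were the only known examples. They do not include a generic cyclic quadrilateral. Lyall and Magyar [17, §1.1] put forward the conjecture that every spherical set occurs at all large scales in some dimension.

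Over finite fields, Lyall, Magyar and Parshall [18] proved a density theorem for spherical sets of $k+2$ points spanning $k$ dimensions. Sun [20] treated spherical sets over large prime fields whose affine relations have bounded integer coefficients.

### New results

A *peeling* of $X$ to a point $x\in X$ is a chain
$$X=X_0\supsetneq X_1\supsetneq\dots\supsetneq X_r=\{x\}$$
in which $X_j$ is obtained from $X_{j-1}$ by deleting all its points on some affine hyperplane. Its *length* is $r$, and its *cost* is $\max_{1\le j\le r}(j+\dim X_{j-1})$. Let $d(X)$ be the least integer such that $X$ has a peeling of cost at most $d(X)$ to each of its points. If $|X|=n\ge2$ and $\dim X=k$, Lemma 4 gives
$$k+1\le d(X)\le\max(k+1,\,n-k+1)\le n.\tag{1}$$

**Theorem 1.** *Let $X$ be a spherical set of $n\geq 2$ points, and let $d\ge d(X)$. Then $X$ occurs at all large scales in $\mathbb R^d$.*

*More precisely, regard $X$ as a subset of $\mathbb R^d$, and let $A\subset\mathbb R^d$ have upper Banach density $\delta>0$. There are cubes $C_m$, with sides tending to infinity, such that*
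$$\rho(\lambda)=\lim_{m\to\infty}\frac1{|C_m|}\int_{C_m}\int_{SO(d)}\prod_{x\in X}1_A(b+\lambda Ux)\,dU\,db\tag{2}$$
*exists for every $\lambda>0$. As $\lambda\to\infty$, $\rho(\lambda)$ converges to a limit that is at least $c(n,\delta)>0$.*

**Corollary 2.**

(a) *A finite set occurs at all large scales in some dimension if and only if it is spherical.*

(b) *A spherical set of dimension $k$ occurs at all large scales in $\mathbb R^{k+1}$ if it has at most $2k$ points or is a product of simplices. This includes cyclic quadrilaterals in $\mathbb R^3$ and $k$-dimensional boxes in $\mathbb R^{k+1}$.*

(c) *Let $X$ be spherical and $d\ge d(X)$. In every finite measurable colouring of $\mathbb R^d$, one colour class contains congruent copies of all sufficiently large dilates of $X$.*

(d) *For such $X$ and $d$, every $A\subset[0,1]^d$ with $|A|\ge\delta>0$ contains congruent copies of $\lambda X$ for all $\lambda$ in an interval of length $c(X,d,\delta)>0$.*

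Measurability is necessary in (c). Pálvölgyi [19] recently disproved the conjecture that all spherical sets are Ramsey. He constructs a cyclic heptagon $P$, integer weights $w_p$ with sum zero, and in each dimension a function $F$, homogeneous of degree $2$ under rational dilations, such that $\sum_p w_pF(p')=-24$ on every congruent copy of $P$. Colouring by short arcs of $F/48$ modulo $1$ therefore avoids $tP$ for every odd integer $t$.

I make no claim about the critical dimension $d=k$, or about finding $X$ at one prescribed scale.

### Method

Write $\mathbb T=\mathbb R^d/\mathbb Z^d$. Unless stated otherwise, functions on $\mathbb T$ are Borel and take values in $[-1,1]$. For $X=\{x_1,\dots,x_n\}$, put
$$\Lambda_\lambda(f_1,\dots,f_n)=\int_{\mathbb T}\int_{SO(d)}\prod_{i=1}^nf_i(b+\lambda Ux_i)\,dU\,db .$$
Theorem 1 is deduced from the following statement.

**Theorem 3.** *If $X$ is spherical and $d\ge d(X)$, then the functions $\lambda\mapsto\Lambda_\lambda(f_1,\dots,f_n)$, over all choices of $f_1,\dots,f_n$, are equicontinuous on $(0,\infty)$.*

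The starting point is the key idea of [18]: Cauchy–Schwarz replaces a rigid configuration by a geometric rectangle, so the count is controlled by a uniformity norm. We iterate that step to obtain orthogonal boxes (§2), and pass from these to ordinary Gowers norms (§3). The inverse theorem then reduces the problem to nilsequences (§4).

The affine relations of $X$ can have arbitrary real coefficients, so the arithmetic counting lemmas for nilsequences do not apply. Instead we show that the polynomial identities satisfied by all copies of $\lambda X$ do not depend on $\lambda$ (§5). This is the only place where sphericity matters. A real-linear separation of bounded from unbounded coefficients transfers this independence to nilsequences (§§6–7).

## 2. From configurations to orthogonal boxes

**Lemma 4.** *The inequalities (1) hold. If $X$ is a product of simplices, then $d(X)=k+1$.*

*Proof.* The first step of any peeling costs $k+1$.

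Fix $x\in X$. Given $X_{j-1}$ of dimension $k_j\ge1$, extend $x$ to an affine basis contained in $X_{j-1}$. Delete a hyperplane that contains the other $k_j$ basis points but not $x$. Then $k_1=k$ and $\sum_jk_j\le n-1$. For $j\ge2$ this gives $k+(j-2)+k_j\le n-1$, so $j+k_j\le n-k+1$.

For a product of simplices, delete at step $j$ the points whose $j$th component differs from that of $x$. These lie on a hyperplane missing the remaining points, and $\dim X_{j-1}\le k-j+1$. ∎

Put $\Delta_hf(y)=f(y)f(y+h)$ and
$$\alpha(f;h_1,\dots,h_r)=\Big|\int_{\mathbb T}\Delta_{h_1}\cdots\Delta_{h_r}f\Big|.$$
The Gowers norms on $\mathbb T$ are given by
$$\|f\|_{U^{r+1}}^{2^{r+1}}=\int_{\mathbb T^r}\alpha(f;h)^2\,dh.\tag{3}$$
They increase with $r$.

For a subspace $V\subset\mathbb R^d$ and $X\subset\mathbb R^k$ with $k\le\dim V$, let
$$\Lambda_{V,X}(f_1,\dots,f_n)=\mathbb E_{b\in\mathbb T}\,\mathbb E_U\prod_if_i(b+Ux_i),$$
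where $U:\mathbb R^k\to V$ is a uniformly random linear isometry. This depends only on the congruence class of the labelled set $X$. If $\dim X<d$, then $\Lambda_\lambda=\Lambda_{\mathbb R^d,\lambda X}$.

**Lemma 5.** *Suppose that $X$ has a peeling to $x_n$ of length $r$ and cost at most $m$. There is an absolutely continuous probability measure $\tau$ on $\mathbb R^r$ such that, whenever $\dim V=m$,*
$$|\Lambda_{V,X}(f_1,\dots,f_n)|^{2^r}\le\mathbb E_u\int\alpha(f_n;t_1u_1,\dots,t_ru_r)\,d\tau(t).$$
*Here $(u_1,\dots,u_r)$ is a uniformly random orthonormal frame in $V$. For $\lambda X$ one may take the dilate of $\tau$ by $\lambda$.*

*Proof.* We use induction on $r$. For $r=0$, both sides equal $|\int f_n|$.

Let $r\ge1$ and $k=\dim X$, so that $k\le m-1$. Choose orthonormal coordinates $x_i=(p_i,a_i)\in\mathbb R^{k-1}\times\mathbb R$ in which the points deleted first are those with $a_i=0$, and $a_n>0$.

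Write $U=(U',v)$. Given $U'$, the vector $v$ is uniform on the unit sphere of $V\cap(\operatorname{im}U')^\perp$, a space of dimension $m-k+1\ge2$. The factors with $a_i=0$ do not depend on $v$. Cauchy–Schwarz in $(b,U')$ therefore gives
$$|\Lambda_{V,X}|^2\le\mathbb E\prod_{i:\,a_i\ne0}f_i(b+U'p_i+a_iv)\,f_i(b+U'p_i+a_iv'),$$
where $v'$ is a conditionally independent copy of $v$.

Put $\sigma=|v-v'|/2$. Its law is absolutely continuous on $(0,1)$. Almost surely
$$v=\sqrt{1-\sigma^2}\,w-\sigma u,\qquad v'=\sqrt{1-\sigma^2}\,w+\sigma u,$$
where $(U',w,u)$ is an orthonormal $(k+1)$-frame. The joint law is $O(V)$-invariant, so this frame is uniform and independent of $\sigma$. In particular, given $(\sigma,u)$, the map $(U',w)$ is a uniform isometry from $\mathbb R^k$ to $V\cap u^\perp$. Hence
$$|\Lambda_{V,X}|^2\le\mathbb E_{\sigma,u}\,\Lambda_{V\cap u^\perp,\,X^\sigma}\big((g_i)_{a_i\neq0}\big),$$
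where
$$X^\sigma=\{(p_i,\sqrt{1-\sigma^2}\,a_i):a_i\ne0\},\qquad g_i(y)=f_i(y-\sigma a_iu)\,f_i(y+\sigma a_iu).$$

The set $X^\sigma$ is an invertible linear image of $X_1$. It therefore has a peeling to its last point of length $r-1$ and cost at most $m-1$. Let $\tau_\sigma$ be the measure supplied by induction; its construction is measurable in $\sigma$.

The function $g_n$ is a translate of $\Delta_{2\sigma a_nu}f_n$. Jensen's inequality and the inductive hypothesis now give the claim, with $\tau$ the law of $(2\sigma a_n,t')$, where $t'$ has conditional law $\tau_\sigma$. This law is absolutely continuous by Fubini's theorem, and it scales as stated. ∎

## 3. Control by Gowers norms

**Proposition 6.** *Let $d\ge d(X)$. There is $s\geq2$ with the following property. For every compact $I\subset(0,\infty)$ and $\varepsilon>0$ there is $\eta>0$ such that*
$$\min_i\|f_i\|_{U^s}\le\eta\quad\Longrightarrow\quad\sup_{\lambda\in I}|\Lambda_\lambda(f_1,\dots,f_n)|\le\varepsilon .$$

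We remove the orthogonality constraints in Lemma 5 by concatenation, an idea of Tao and Ziegler [22]. Our argument is a Gaussian version of those of Kuca [14] and Kravitz–Kuca–Leng [13].

For positive semidefinite $d\times d$ matrices $S_1,\dots,S_p$, $p\geq1$, put
$$[f]_{S_1,\dots,S_p}=\mathbb E_h\int_{\mathbb T}\Delta_{h_1}\cdots\Delta_{h_p}f,$$
where the $h_j$ are independent centred Gaussian vectors with covariances $S_j$. This is symmetric in the $S_j$. Each $h_j$ is a difference of two independent Gaussians of covariance $S_j/2$. The usual box-norm inequalities therefore give $0\le[f]_{S_1,\dots,S_p}\le1$, $(\int f)^2\le[f]_{S_1}$, and the Gowers–Cauchy–Schwarz bound
$$\Big|\mathbb E_h\int_{\mathbb T}\prod_{\omega\in\{0,1\}^p}f_\omega(y+\omega\cdot h)\,dy\Big|\le[f_0]_{S_1,\dots,S_p}^{1/2^p}.\tag{4}$$

From now on the matrices are random and may depend on one another. A prime denotes an independent copy of the whole tuple.

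**Lemma 7.** *With $S_*=(S_2,\dots,S_p)$,*
$$\big(\mathbb E[f]_{S_1,S_*}\big)^{2^{2p-1}}\le\mathbb E[f]_{S_1+S_1',\,S_*,\,S_*'}.$$

*Proof.* We have $\mathbb E[f]_{S_1,S_*}=\int f\mathcal D$, where
$$\mathcal D(y)=\mathbb E_{S,h}\ f(y+h_1)\prod_{\omega\in\{0,1\}^{p-1}\setminus\{0\}}\Delta_{h_1}f(y+\omega\cdot h_*).$$
Its square is at most $\int\mathcal D^2$.

Expand $\int\mathcal D^2$ and fix $S,S',h_1,h_1'$. The remaining average has the form (4), in the $2p-2$ increments $h_*,h_*'$. The function at vertex $0$ is $f(y+h_1)f(y+h_1')$, and the function at $(\omega,\omega')$ is $1$ if both $\omega$ and $\omega'$ are nonzero. So this average is at most
$$[\Delta_{h_1-h_1'}f]_{S_*,S_*'}^{1/2^{2p-2}}.$$
For $p=1$ it simply equals $\int\Delta_{h_1-h_1'}f$. Since $h_1-h_1'$ has covariance $S_1+S_1'$, Jensen's inequality finishes the proof. ∎

**Lemma 8.** *Given a random tuple $(S_1,\dots,S_r,R_1,\dots,R_q)$, there are a random tuple $T$ and $C\ge1$ such that*
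$$\big(\mathbb E[f]_{S,R}\big)^C\le\mathbb E[f]_T\quad\text{for all }f,$$
*and each entry of $T$ has the law of some $R_i$ or of some $S_j+S_j'$. The constant $C$, the length of $T$, and which of these laws occurs in each position depend only on $r$ and $q$.*

*Proof.* We use induction on $r$, for all $q$ at once. The case $r=0$ is trivial.

Let $r\ge1$ and $S_*=(S_2,\dots,S_r)$. By Lemma 7, a power of $\mathbb E[f]_{S,R}$ is at most
$$\mathbb E[f]_{S_*',\,S_*,\,S_1+S_1',\,R,\,R'}.$$
Condition on $(S',R')$ and on the increments $h_2',\dots,h_r'$ belonging to $S_*'$. Apply the inductive hypothesis to the function $\Delta_{h_2'}\cdots\Delta_{h_r'}f$, with $S_*$ in the role of $S$ and $(S_1+S_1',R,R')$ in the role of $R$.

This produces a tuple $\widetilde T$ whose conditional law depends on $(S',R')$ but not on the increments. The dependence is measurable, since the construction only takes sums and conditionally independent copies. Unconditionally, every entry of $\widetilde T$ has one of the permitted laws. By Jensen's inequality, a power of $\mathbb E[f]_{S,R}$ is at most $\mathbb E[f]_{S_*',\widetilde T}$.

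Apply the inductive hypothesis once more, with $S_*'$ in the role of $S$ and $\widetilde T$ in the role of $R$. ∎

*Proof of Proposition 6.* By relabelling and monotonicity of the Gowers norms, it suffices to treat $f_n$. Take $r$ and $\tau$ from Lemma 5 with $V=\mathbb R^d$. Let $\gamma$ be standard Gaussian measure on $\mathbb R^r$. Then
$$\mathbb E_u\int\alpha(f;t_1u_1,\dots,t_ru_r)^2\,d\gamma(t)\le\mathbb E[f]_{u_1u_1^{\mathsf T},\dots,u_ru_r^{\mathsf T},\,\mathrm{Id}}.\tag{5}$$

Each matrix on the right has positive rank, and its law is invariant under orthogonal conjugation. If $S$ has such an invariant law and has rank at least $\ell$ almost surely, where $1\le\ell<d$, then $S+S'$ has an invariant law and rank at least $\ell+1$ almost surely. Indeed, its range is the sum of the two ranges, and two independent uniform $\ell$-planes are almost surely distinct.

Apply Lemma 8, with $q=0$, a total of $d-1$ times. A fixed power of the right side of (5) is then at most $\mathbb E[f]_{T_1,\dots,T_p}$, with all $T_j$ almost surely positive definite. Consequently it is at most
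$$\int_{\mathbb T^p}\alpha(f;h)\,w(h)\,dh$$
for a probability density $w$ independent of $f$.

Put $s=p+1$. Along any sequence of functions with $\|f\|_{U^s}\to0$, identity (3) shows that $\alpha(f;\cdot)\to0$ in measure on $\mathbb T^p$. Hence (5) tends to zero. The bounded functions
$$t\longmapsto\mathbb E_u\,\alpha(f;t_1u_1,\dots,t_ru_r)$$
therefore tend to zero in $L^1(\gamma)$. Their integrals against any function in $L^1(\mathbb R^r)$ tend to zero, uniformly on compact subsets of $L^1(\mathbb R^r)$. The densities of the dilates of $\tau$ by $\lambda\in I$ form such a compact set. Lemma 5 completes the proof. ∎

## 4. Approximation by nilsequences

A *nilmanifold* is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. A subspace of the Lie algebra $\mathfrak g$, or a linear functional on it, is *rational* if it is defined over the $\mathbb Q$-span of $\log\Gamma$. We use the following standard facts [3, Chapter 5].

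- The centre and the terms of the lower central series are rational.
- A connected subgroup with rational Lie algebra meets $\Gamma$ in a lattice.
- The set $\log\Gamma$ contains an additive lattice of $\mathfrak g$.
- A discrete subgroup whose logarithms span $\mathfrak g$ is a lattice.

A map $g:\mathbb R^d\to G$ is *polynomial of degree at most $D$* if $\log g$ is.

We use the inverse theorem of Green, Tao and Ziegler [10]; see also Leng, Sah and Sawhney [15]. For $a:[N]\to[-1,1]$, let $\|a\|_{U^s[N]}^{2^s}$ be the average of $\prod_{\omega\in\{0,1\}^s}a(m+\omega\cdot h)$ over the parallelepipeds contained in $[N]=\{1,\dots,N\}$.

**Inverse theorem.** *For $s\ge2$ and $\eta>0$ there are a nilmanifold $G/\Gamma$, an integer $D$, a compact set $\mathcal K\subset C(G/\Gamma;[-1,1])$ and $c>0$ with the following property. If $\|a\|_{U^s[N]}\ge\eta$, then*
$$\Big|\frac1N\sum_{m=1}^Na(m)F(g(m)\Gamma)\Big|\ge c$$
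*for some $F\in\mathcal K$ and some polynomial $g:\mathbb R\to G$ of degree at most $D$.*

The statement in [10] has a finite list of nilmanifolds and complex functions of bounded Lipschitz norm. Taking the product of the nilmanifolds, and real or imaginary parts, gives this form.

A family of functions on $[0,1)^d$ has *bounded complexity* if its members have the form $F(g(y)\Gamma)$, with $G/\Gamma$ fixed, $g:\mathbb R^d\to G$ polynomial of bounded degree, and $F$ in a fixed compact subset of $C(G/\Gamma)$. We regard these as functions on $\mathbb T$. By passing to product nilmanifolds, one sees that bounded complexity is preserved by finite unions, and by applying a fixed continuous function to members of finitely many such families.

We also need a group of polynomial maps. Let $\mathfrak g_j$ be the lower central series of $\mathfrak g$, and put
$$\mathfrak p=\sum_{j\ge1}\mathfrak g_j\otimes\mathbb R[y_1,\dots,y_d]_{\le jD},\qquad\mathcal P=\exp\mathfrak p.\tag{6}$$
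Under pointwise multiplication, $\mathcal P$ is a finite-dimensional, simply connected nilpotent Lie group. It contains every polynomial map of degree at most $D$.

The subgroup $\mathcal P_\Gamma=\{p:p(\mathbb Z^d)\subset\Gamma\}$ is discrete. If $L\subset\log\Gamma$ is an additive lattice, then $\log\mathcal P_\Gamma$ contains $\sum_j(L\cap\mathfrak g_j)\otimes\mathbb Z[y]_{\le jD}$, which spans $\mathfrak p$. Thus $\mathcal P_\Gamma$ is a lattice.

**Lemma 9.** *For $s\ge2$ and $\eta>0$ there are $c>0$ and a bounded-complexity family of $[-1,1]$-valued functions such that every $f$ with $\|f\|_{U^s}\ge\eta$ satisfies $\int_{\mathbb T}f\phi\ge c$ for some $\phi$ in the family.*

*Proof.* **Discretisation.** For $m\in\{0,\dots,N-1\}^d$, let $a_N(m)$ be the mean of $f$ on $(m+[0,1)^d)/N$. As $N\to\infty$,
$$a_N(\lfloor Ny\rfloor)\to f(y)\ \text{ in }L^1,\qquad\|a_N\|_{U^s((\mathbb Z/N)^d)}\to\|f\|_{U^s}.$$
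Both statements are clear for continuous $f$, and follow in general by $L^1$ approximation.

Take $N$ to be a large multiple of $4$, and split $\{0,\dots,N-1\}^d$ into $4^d$ boxes of side $N/4$. By the triangle inequality, one box $B$ has $\|a_N1_B\|_{U^s}\ge\eta/(2\cdot4^d)$.

Let $\kappa(m)=1+\sum_jN^{j-1}m_j$. For points of $B$, a relation $m+m'=m''+m'''$ holds modulo $N$ if and only if it holds for their images under $\kappa$. So $\kappa$ matches the parallelepipeds in $B$ with those in $\kappa(B)$. The interval $[N^d]$ contains at most $N^{d(s+1)}$ parallelepipeds, and therefore
$$\|(a_N1_B)\circ\kappa^{-1}\|_{U^s[N^d]}\ge\eta/(2\cdot4^d).$$
For large $N$, the inverse theorem now gives
$$\Big|\int_{B^*}f(y)\,F\big(g(\lfloor Ny\rfloor)\Gamma\big)\,dy\Big|\ge c_0.\tag{7}$$
Here $B^*$ is one of $4^d$ fixed cubes, $F\in\mathcal K$, and $g:\mathbb R^d\to G$ has degree at most $D$. The data $c_0,G/\Gamma,D,\mathcal K$ depend only on $s,\eta,d$.

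**Removing the integer part.** We use the standard lift to a group of polynomial maps. Let $\widetilde G=\mathbb R^d\ltimes\mathcal P$, with
$$(t,p)(t',p')=(t+t',\,p(\cdot-t')p').$$
Translations act unipotently on $\mathfrak p$, so $\widetilde G$ is nilpotent. It has the lattice $\widetilde\Gamma=\mathbb Z^d\ltimes\mathcal P_\Gamma$.

Fix a continuous $\psi:\mathbb R^d\to[0,1]$ supported in $(0,1)^d$ with $\int\psi\ge1-c_0/4$. The function
$$\widetilde F(t,p)=\sum_{m\in\mathbb Z^d}\psi(t-m)F(p(m)\Gamma)$$
is continuous and right $\widetilde\Gamma$-invariant. The map $F\mapsto\widetilde F$ is a linear contraction, so $\widetilde F$ lies in a fixed compact set. The map $y\mapsto(Ny,g)=(Ny,1)(0,g)$ is polynomial of degree at most the step of $\widetilde G$. Moreover, $\widetilde F(Ny,g)$ is within $c_0/4$ of $F(g(\lfloor Ny\rfloor)\Gamma)$ in $L^1([0,1)^d)$.

For each of the cubes $B^*$, fix a continuous $\beta:\mathbb T\to[0,1]$ within $c_0/4$ of $1_{B^*}$ in $L^1$. The functions $\pm\beta(y)\widetilde F(Ny,g)$ have bounded complexity. By (7), one of them has correlation at least $c_0/2$ with $f$. ∎

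**Lemma 10.** *For $s\ge2$ and $\eta>0$ there is a bounded-complexity family of $[-1,1]$-valued functions such that every $f$ satisfies $\|(f-\phi)/2\|_{U^s}\le\eta$ for some $\phi$ in the family.*

*Proof.* We use the boosting form of the energy increment [23]. Start with $\phi_0=0$. If $\phi_j$ fails, Lemma 9 gives $\theta_j$ with $\int(f-\phi_j)\theta_j\ge2c$. Let $\phi_{j+1}$ be $\phi_j+c\theta_j$, truncated to $[-1,1]$. Truncation does not increase the distance from $f$, so
$$\|f-\phi_{j+1}\|_2^2\le\|f-\phi_j\|_2^2-3c^2.$$
The process stops within $1/(3c^2)$ steps. ∎

## 5. Polynomial identities do not depend on the scale

From now on $X$ is spherical. After a translation and a dilation, we may assume that
$$|x_1|=\dots=|x_n|=1.$$

**Lemma 11.** *Let $d\ge2$, and let $P_1,\dots,P_n$ be real polynomials on $\mathbb R^d$ vanishing at $0$. Put*
$$\Phi(b,U,t)=\sum_iP_i(b+tUx_i),\qquad(b,U,t)\in\mathbb R^d\times SO(d)\times\mathbb R.$$
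*If $\Phi(\cdot,\cdot,t_0)$ is constant for one $t_0>0$, then $\Phi$ vanishes identically.*

*Proof.* Let $L_{jl}$ be the vector field on $SO(d)$ generated by left multiplication by rotations of the $(j,l)$ coordinate plane. Put $\Omega=\sum_{j<l}L_{jl}^2$.

With $\mathsf E=y\cdot\nabla$, the polar form of the Laplacian is
$$|y|^2\nabla^2=\mathsf E(\mathsf E+d-2)+\sum_{j<l}(y_j\partial_l-y_l\partial_j)^2 .$$
Apply this to $y\mapsto P_i(b+y)$ at $y=tUx_i$. Since $|y|^2=t^2$ for *every* $i$, we can sum over $i$ to obtain the Darboux-type equation
$$t^2\nabla_b^2\Phi=(t\partial_t)(t\partial_t+d-2)\Phi+\Omega\Phi.\tag{8}$$

Let $a$ be the constant value of $\Phi$ at $t_0$. Then $\Phi-a$ also satisfies (8), and it is a polynomial in $b$ and $t$. Suppose it is nonzero. Choose a monomial in $b$ of maximal degree with nonzero coefficient, and write that coefficient as $\sum_{m\ge0}t^m\varphi_m(U)$. This monomial does not occur on the left of (8). Hence
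$$\Omega\varphi_m=-m(m+d-2)\varphi_m\quad\text{for all }m.$$
These eigenvalues are distinct, so the nonzero $\varphi_m$ are linearly independent. But $\sum_mt_0^m\varphi_m=0$, a contradiction.

Thus $\Phi\equiv a$. Setting $b=0$ and $t=0$ gives $a=0$. ∎

## 6. An equidistribution criterion

Let $M=\mathbb R^d\times SO(d)$, a connected real-analytic manifold, with measure $dz=db\,dU$. Let $\mathcal F$ be a finite-dimensional space of real-analytic functions on $M$ containing the constants. For a nilmanifold $H/\Gamma_H$, a *horizontal functional* is a nonzero rational linear functional on $\mathfrak h$ that vanishes on $[\mathfrak h,\mathfrak h]$.

We use the classical equidistribution theorem for nilflows [1]. If $v\in\mathfrak h$, and $K$ is the connected subgroup whose Lie algebra is the smallest rational subalgebra containing $v$, then $t\mapsto\exp(tv)\Gamma_H$ is equidistributed in $K\Gamma_H/\Gamma_H$ with respect to its Haar measure.

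The next lemma is related to the criteria of Green–Tao [9] and Kra–Shah–Sun [12]. Its proof uses the method, familiar from homogeneous dynamics, of finding a flow that preserves the limit measure.

**Lemma 12.** *Let $Q_\nu:M\to H$ satisfy $\log Q_\nu\in\mathcal F\otimes\mathfrak h$. Suppose that $\chi(\log Q_\nu)\to\infty$ in $\mathcal F/\mathbb R$ for every horizontal functional $\chi$. Then*
$$\int_Mw(z)\,\Psi\big(z,Q_\nu(z)\Gamma_H\big)\,dz\longrightarrow\int_Mw(z)\int_{H/\Gamma_H}\Psi(z,x)\,dx\,dz$$
*for every compactly supported $w\in L^1(M)$ and every continuous $\Psi$ on $M\times H/\Gamma_H$.*

*Proof.* By Stone–Weierstrass, it suffices to treat $\Psi=\Psi(x)$. We use induction on $\dim H$, the case $\dim H=0$ being trivial.

Let $Z$ be the centre of $H$. If $Z_1\le Z$ is a rational one-parameter subgroup, the hypotheses pass to $H/Z_1$. So the conclusion holds for $Z_1$-invariant $\Psi$.

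Suppose that $\dim Z\ge2$. The eigenfunctions of the torus $Z/(Z\cap\Gamma_H)$ span a dense subspace of $C(H/\Gamma_H)$. Each is invariant under some $Z_1$, so we are done.

Now suppose that $\dim Z=1$. By weak-$*$ compactness, every subsequence has a further subsequence along which
$$\int w(z)\,\Psi(Q_\nu(z)\Gamma_H)\,dz\to\int w(z)\int\Psi\,d\mu_z\,dz$$
for all $w$ and $\Psi$, where $(\mu_z)$ is a measurable family of probability measures. By induction, almost every $\mu_z$ projects to Haar measure on $H/Z\Gamma_H$. It remains to show that almost every $\mu_z$ is $Z$-invariant, since it is then Haar measure.

**Step 1: almost every $\mu_z$ is invariant under a nontrivial one-parameter subgroup.** Work in a relatively compact ball $B$ of an analytic chart. The logarithmic derivatives
$$v_{\nu,j}=(\partial_jQ_\nu)Q_\nu^{-1}=\sum_{l\ge0}\frac{(\operatorname{ad}\log Q_\nu)^l}{(l+1)!}\,\partial_j\log Q_\nu$$
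lie in a fixed finite-dimensional space of analytic $\mathfrak h$-valued functions. For horizontal $\chi$ we have $\chi(v_{\nu,j})=\partial_j\chi(\log Q_\nu)$. By analytic continuation, $\max_j\sup_B|\partial_j\varphi|$ is a norm on $\mathcal F/\mathbb R$. Hence
$$\ell_\nu:=\max_j\sup_B|v_{\nu,j}|\to\infty.$$
Along a subsequence, for some fixed $j$, the functions $v_{\nu,j}/\ell_\nu$ converge uniformly to an analytic function $v\not\equiv0$. In particular, $v(z)\ne0$ almost everywhere on $B$.

For smooth $\Psi$, write $D_v\Psi(x)=\frac{d}{dt}\Psi(\exp(tv)x)|_{t=0}$. Then
$$\partial_j\big[\Psi(Q_\nu\Gamma_H)\big]=(D_{v_{\nu,j}}\Psi)(Q_\nu\Gamma_H).$$
Multiply by a test function in $C_c^\infty(B)$, divide by $\ell_\nu$, and integrate. The left side tends to zero by integration by parts. It follows that $\int D_{v(z)}\Psi\,d\mu_z=0$ for almost every $z\in B$. Using a countable $C^1$-dense set of functions $\Psi$, we conclude that almost every $\mu_z$ is invariant under $\exp(\mathbb Rv(z))$.

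**Step 2: central invariance.** Let $\mu$ be invariant under $\exp(\mathbb Rv)$, with $v\ne0$, and suppose that $\mu$ projects to Haar measure on $H/Z\Gamma_H$. The span $\mathfrak n$ of $\operatorname{Ad}(H)v$ is a nonzero ideal. It therefore meets the centre of $\mathfrak h$ nontrivially, and so contains it.

For a rational subspace $\mathfrak k\not\supset\mathfrak n$, the set $\{h:\operatorname{Ad}(h^{-1})v\in\mathfrak k\}$ is a proper algebraic subset of $H$. The union of these countably many sets is Haar-null and right $Z\Gamma_H$-invariant. Its image in $H/\Gamma_H$ is therefore $\mu$-null.

For $h$ outside this union, the smallest rational subalgebra containing $\operatorname{Ad}(h^{-1})v$ contains $\mathfrak n$, and hence the centre. By the theorem on nilflows, the orbit
$$\exp(tv)h\Gamma_H=h\exp\big(t\operatorname{Ad}(h^{-1})v\big)\Gamma_H$$
is equidistributed with respect to a $Z$-invariant measure. By flow invariance and dominated convergence, $\mu$ is an average of these measures. So $\mu$ is $Z$-invariant. ∎

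## 7. Proof of Theorem 3

**Proposition 13.** *Fix a nilmanifold $G/\Gamma$ and a compactly supported $w\in L^1(M)$. For $1\le i\le n$ and $\nu\in\mathbb N$, let $g_{i,\nu}:\mathbb R^d\to G$ be polynomial of degree at most $D$, and let $F_{i,\nu}$ lie in a fixed compact subset of $C(G/\Gamma)$. Put*
$$I_\nu(t)=\int_Mw(b,U)\prod_iF_{i,\nu}\big(g_{i,\nu}(b+tUx_i)\Gamma\big)\,db\,dU .$$
*If $\lambda_\nu$ and $\lambda_\nu'$ both tend to $\lambda>0$, then $I_\nu(\lambda_\nu)-I_\nu(\lambda_\nu')\to0$.*

*Proof.* The hypotheses pass to subsequences, so it suffices to prove convergence along one subsequence.

**Step 1: bounded and unbounded coefficients.** Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "Most $\nu$" means a set of $\nu$ belonging to $\mathcal U$. Let ${}^*\mathbb R=\mathbb R^{\mathbb N}/\mathcal U$, and let $\mathcal O$ be the real subspace represented by bounded sequences. Choose a complement *as real vector spaces*:
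$${}^*\mathbb R=\mathcal O\oplus W .$$
A sequence in a finite-dimensional real vector space $E$ defines an element of $E\otimes{}^*\mathbb R$. We use two facts. A fixed linear map $E\to E'$ sends $E\otimes W$ into $E'\otimes W$. A nonzero element of $E\otimes W$ tends to infinity along $\mathcal U$.

We claim that any sequence $p_\nu$ in a simply connected nilpotent Lie group with Lie algebra $\mathfrak l$ factors as
$$p_\nu=e_\nu q_\nu,\qquad(e_\nu)\text{ bounded},\qquad(\log q_\nu)\in\mathfrak l\otimes W .$$
Let $\mathfrak l_j$ be the lower central series. Suppose that we have a factorisation with $e$ bounded and $\log q=a+o$, where $a\in\mathfrak l\otimes W$ and $o\in\mathfrak l_j\otimes\mathcal O$. For $j=1$ we can take $q=p$. Replace $q$ by $\exp(-o)q$ and $e$ by $e\exp(o)$. By the Baker–Campbell–Hausdorff formula, the new $\log q$ lies in
$$a+\mathfrak l_{j+1}\otimes{}^*\mathbb R\ \subset\ \mathfrak l\otimes W+\mathfrak l_{j+1}\otimes\mathcal O .$$
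Iteration proves the claim.

The maps $g_{i,\nu}$ lie in the group $\mathcal P$ of (6). After multiplying on the right by constants from $\Gamma$, we may assume that $g_{i,\nu}(0)$ is bounded. Apply the claim to $g_{i,\nu}(0)^{-1}g_{i,\nu}$ in the group $\{p\in\mathcal P:p(0)=1\}$. This gives
$$g_{i,\nu}=e_{i,\nu}q_{i,\nu},\qquad q_{i,\nu}(0)=1,\qquad(\log q_{i,\nu})_\nu\in\mathfrak p\otimes W,$$
with $e_{i,\nu}$ bounded in $\mathcal P$. Along $\mathcal U$ we have $e_{i,\nu}\to e_i$ in $\mathcal P$, and $F_{i,\nu}\to F_i$ uniformly.

**Step 2: one subgroup for all scales.** Define
$$Q_\nu^t(b,U)=\big(q_{i,\nu}(b+tUx_i)\big)_{i=1}^n\in G^n .$$
Choose a rational subalgebra $\mathfrak h\subset\mathfrak g^n$ of least dimension that, for most $\nu$, contains $\log Q_\nu^t(b,U)$ for all $b,U,t$. Put $H=\exp\mathfrak h$ and $\Gamma_H=H\cap\Gamma^n$.

Let $D'$ bound the degrees of the elements of $\mathfrak p$. Let $E$ be the space of $n$-tuples of real polynomials on $\mathbb R^d$ of degree at most $D'$ that vanish at $0$. Let $\mathcal F$ consist of the functions on $M$ given by polynomials of degree at most $D'$ in $b$ and the entries of $U$. Define
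$$\mathcal R_t:E\to\mathcal F,\qquad(\mathcal R_tP)(b,U)=\sum_iP_i(b+tUx_i),\qquad E_0=\bigcap_{t\in\mathbb R}\ker\mathcal R_t .$$
By Lemma 11, $\mathcal R_t$ induces an injection $E/E_0\to\mathcal F/\mathbb R$ for every $t>0$. These maps depend continuously on $t$, so they are uniformly bounded below for $t$ near $\lambda$.

Let $\chi$ be a horizontal functional on $\mathfrak h$. Extend it to a linear functional $(\chi_1,\dots,\chi_n)$ on $\mathfrak g^n$, and put $P_\nu=(\chi_i\circ\log q_{i,\nu})_i\in E$. Then
$$(P_\nu)\in E\otimes W,\qquad\chi(\log Q_\nu^t)=\mathcal R_tP_\nu .$$
If $P_\nu\in E_0$ for most $\nu$, then the rational subalgebra $\mathfrak h\cap\ker\chi$ contradicts the minimality of $\mathfrak h$. So the image of $(P_\nu)$ in $(E/E_0)\otimes W$ is nonzero, and it tends to infinity along $\mathcal U$. Therefore
$$\chi(\log Q_\nu^{\lambda_\nu})\to\infty\quad\text{and}\quad\chi(\log Q_\nu^{\lambda_\nu'})\to\infty\quad\text{in }\mathcal F/\mathbb R$$
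along $\mathcal U$.

**Step 3: the common limit.** There are countably many $\chi$. We can therefore pass to an ordinary subsequence along which all the above limits hold and every $Q_\nu^t$ takes values in $H$.

Replacing $F_{i,\nu}$ by $F_i$, and $e_{i,\nu}(b+\lambda_\nu Ux_i)$ by $e_i(b+\lambda Ux_i)$, changes $I_\nu(\lambda_\nu)$ by $o(1)$. Lemma 12 then gives
$$I_\nu(\lambda_\nu)\to\int_Mw(b,U)\int_{H/\Gamma_H}\prod_iF_i\big(e_i(b+\lambda Ux_i)h_i\Gamma\big)\,dh\,db\,dU .$$
The same argument gives the same limit for $I_\nu(\lambda_\nu')$. ∎

*Proof of Theorem 3.* Suppose that the theorem fails. Then there are $\varepsilon>0$, sequences $\lambda_\nu,\lambda_\nu'\to\lambda>0$, and functions $f_{i,\nu}$ such that
$$|(\Lambda_{\lambda_\nu}-\Lambda_{\lambda_\nu'})(f_{1,\nu},\dots,f_{n,\nu})|\ge\varepsilon .$$
By Proposition 6, Lemma 10 and multilinearity, the same holds with $\varepsilon/2$ for functions $\phi_{i,\nu}$ from a single family of bounded complexity. As periodic functions on $\mathbb R^d$, these have the form
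$$\phi_{i,\nu}(y)=\sum_{m\in\mathbb Z^d}1_{[0,1)^d}(y-m)\,F_{i,\nu}\big(g_{i,\nu}(y-m)\Gamma\big).$$
Thus, for $t$ near $\lambda$, the count $\Lambda_t(\phi_{1,\nu},\dots,\phi_{n,\nu})$ is a fixed finite sum of integrals as in Proposition 13. The polynomial maps are $g_{i,\nu}(\cdot-m_i)$, and the weights are
$$w_t(b,U)=1_{[0,1)^d}(b)\prod_i1_{[0,1)^d}(b+tUx_i-m_i).$$
As $t\to\lambda$, we have $w_t\to w_\lambda$ in $L^1(M)$. Proposition 13, applied with $w=w_\lambda$, shows that each term contributes $o(1)$ to the difference. This is a contradiction. ∎

## 8. Proof of Theorem 1 and Corollary 2

We use two further published results.

- **Multidimensional Szemerédi theorem** (Furstenberg–Katznelson [6]). There is $J=J(n,\delta)$ such that every subset of $[J]^n$ of density at least $\delta/2$ contains a set $\{v,v+j\mathbf e_1,\dots,v+j\mathbf e_n\}$ with $j\ge1$.
- **Norm convergence** (Tao [21]). If $T_1,\dots,T_n$ are commuting invertible measure-preserving maps of a probability space, and $f_1,\dots,f_n\in L^\infty$, then $\frac1N\sum_{j=1}^N\prod_if_i\circ T_i^j$ converges in $L^2$.

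*Proof of Theorem 1.* Passing to a subset of the same measure, we may assume that $A$ is Borel. Choose cubes $C_m$ with sides tending to infinity and $|A\cap C_m|/|C_m|\to\delta$. Let $\rho_m(\lambda)$ be the average in (2) before the limit is taken.

**Step 1: slow variation.** Let $\omega$ be a common modulus of continuity on $[1/10,1/5]$ for the functions in Theorem 3. Fix $\lambda>0$, and tile $\mathbb R^d$ by cubes $B$ of side $\lambda$. Let $B^+$ be the concentric cube of side $10\lambda$. If $\lambda\le t\le2\lambda$, any copy of $tX$ with first point in $B$ lies in $B^+$.

Identify $B^+$ with $\mathbb T$ by scaling. Let $f^B$ be the tuple corresponding to $(1_{A\cap B},1_{A\cap B^+},\dots,1_{A\cap B^+})$. Sorting copies by their first point, and discarding a boundary layer of $C_m$, gives
$$\rho_m(t)=\frac{(10\lambda)^d}{|C_m|}\sum_{B\subset C_m}\Lambda_{t/(10\lambda)}(f^B)+o_{m\to\infty}(1).$$
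There are at most $|C_m|/\lambda^d$ terms. Hence
$$\limsup_{m\to\infty}|\rho_m(t)-\rho_m(\lambda)|\le10^d\,\omega\Big(\frac{t-\lambda}{10\lambda}\Big)\qquad(\lambda\le t\le2\lambda).\tag{9}$$

Pass to a subsequence along which $\rho_m$ converges at every positive rational. By (9), it converges at every $\lambda>0$. The limit $\rho$ is a uniformly continuous function of $\log\lambda$.

**Step 2: convergence at infinity.** Choose $b\in C_m$ and $U\in SO(d)$ uniformly, and define a random element $\xi$ of $\{0,1\}^{\mathbb Z^n}$ by
$$\xi(v)=1_A\Big(b+\sum_iv_iUx_i\Big).$$
Let $\mu$ be a weak limit point of its laws as $m\to\infty$. Shifting $v$ amounts to translating $b$ by a bounded vector, so $\mu$ is invariant under the $n$ coordinate shifts. For positive integers $j$,
$$\rho(j)=\mu\{\xi:\xi(j\mathbf e_1)=\dots=\xi(j\mathbf e_n)=1\}.$$

By Tao's theorem, the Cesàro averages of $\rho(j)$ converge to some $L$. For each fixed $\varepsilon>0$, the averages of $\rho$ over the integers in $[\lambda,(1+\varepsilon)\lambda]$ therefore also tend to $L$ as $\lambda\to\infty$. By (9), for $\varepsilon\le1$ these averages differ from $\rho(\lambda)$ by at most $10^d\omega(\varepsilon/10)$. Letting $\varepsilon\to0$ shows that $\rho(\lambda)\to L$.

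**Step 3: positivity.** We use Varnavides' averaging argument. Fix $t>0$. With $b$ and $U$ as above, the random set
$$\Big\{v\in[J]^n:b+t\sum_iv_iUx_i\in A\Big\}$$
has expected density $\delta+o(1)$. With probability at least $\delta/2-o(1)$ its density is at least $\delta/2$. It then contains $v+j\mathbf e_1,\dots,v+j\mathbf e_n$ for some $v\in[J]^n$ and $j\in[J]$. For fixed $v$ and $j$, the probability of this event tends to $\rho(jt)$. The union bound gives
$$\sum_{j=1}^J\rho(jt)\ge\frac{\delta}{2J^n}.\tag{10}$$
Letting $t\to\infty$ gives $L\ge\delta/(2J^{n+1})$.

In particular, $\rho(\lambda)>0$ for all large $\lambda$. For each such $\lambda$, the set $A$ contains $b+\lambda UX$ for some $b$ and $U$. ∎

*Proof of Corollary 2.* (a) Sufficiency is Theorem 1. For completeness we recall Graham's proof of necessity [8]. If $X$ is not spherical, then $|x|^2$ does not agree on $X$ with an affine function. So there are real numbers $c_i$ with
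$$\sum c_i=0,\qquad\sum c_ix_i=0,\qquad\sum c_i|x_i|^2=1.$$
Every congruent copy $(y_i)$ of $\lambda X$ then satisfies $\sum c_i|y_i|^2=\lambda^2$. The Bohr set
$$\mathcal B=\{t\in\mathbb R:\operatorname{dist}(c_it,\mathbb Z)<1/(2n)\text{ for all }i\}$$
contains intervals of a fixed length with bounded gaps. Hence $\{y:|y|^2\in\mathcal B\}$ has positive upper density. It contains no copy of $\lambda X$ when $\lambda^2\in\mathbb Z+\frac12$.

(b) Combine Theorem 1 with Lemma 4.

(c) Some colour class has positive upper Banach density.

(d) We may assume that $|A|=\delta$. Apply (10) to the periodic set $A+3\mathbb Z^d$, with $J=J(n,3^{-d}\delta)$ and $t=1/(2J)$. It gives $\lambda_1\in[1/(2J),1/2]$ with
$$\rho(\lambda_1)\ge3^{-d}\delta/(2J^{n+1}).$$
Here $\rho(\lambda)=\Lambda_{\lambda/3}(f,\dots,f)$, where $f$ is the indicator of $A/3$ in $\mathbb T$. By Theorem 3, $\rho$ is positive on $[\lambda_1,\lambda_1+c]$ for some $c=c(X,d,\delta)\in(0,1/2)$. The resulting copies have diameter less than $2$, so each lies in a single translate of $A$. ∎
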